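\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{question}[theorem]{Question}
\newtheorem{claim}[theorem]{Claim}

\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\actdim}{actdim}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\Map}{Map}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\Sph}{\mathbb S}
\newcommand{\X}{\mathcal X}
\newcommand{\ep}{\epsilon}
\newcommand{\de}{\delta}
\newcommand{\pair}[1]{\langle #1\rangle}
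\newcommand{\p}[1]{\medskip\noindent\textbf{#1.}}

\title{The action dimension of $\Out(F_n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The action dimension of a group is the least dimension of a contractible manifold on which it acts properly. Bestvina, Kapovich and Kleiner showed that it equals $4n-6$ for torsion-free finite-index subgroups of $\Out(F_n)$. We show that for $\Out(F_n)$ itself, and for $\Aut(F_n)$, it is $n^3/6+O(n^2)$.
\end{abstract}

\maketitle

\section{Introduction}

Let $F_n$ be the free group with basis $a_1,\dots,a_n$. For a discrete group $G$, let $\actdim(G)$ be the least dimension of a contractible topological manifold with a properly discontinuous action of $G$. This invariant was introduced by Bestvina--Kapovich--Kleiner \cite{BKK}.

For arithmetic groups and mapping class groups, the classical manifolds are optimal. The symmetric space gives $\actdim(\SL_n(\Z))=\binom{n+1}2-1$ by Bestvina--Feighn \cite{BF}, and Teichm\"uller space gives action dimension $6g-6$ for the mapping class group of genus $g\ge2$ by Despotovic \cite{Desp}. The corresponding space for $\Out(F_n)$ is Outer space \cite{CV}, which is not a manifold when $n\ge3$.

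\begin{problem}\label{prob}
What is the action dimension of $\Out(F_n)$?
\end{problem}

The results of \cite{BKK} give $\actdim(G_0)=4n-6$ for every torsion-free finite-index subgroup $G_0<\Out(F_n)$. The upper bound comes from thickening the $(2n-3)$-dimensional spine of Outer space, and it is pointed out in \cite{BKK} that such bounds fail in the presence of torsion. For $\Out(F_n)$ itself one obtains the lower bound $4n-6$ and, by coinduction, the upper bound $(4n-6)[\Out(F_n):G_0]$. We know of no improvement of either bound in the literature. We solve Problem \ref{prob} asymptotically.

Let $\phi\in\Aut(F_n)$ be given by
\[a_1\mapsto a_3a_1a_3^{-1},\qquad a_2\mapsto a_3^{-1}a_2a_3,\qquad a_i\mapsto a_i\quad(i\ge3).\]
For $n\ge4$ its image in $\Out(F_n)$ has infinite order.

\begin{mainthm}\label{thm:lower}
Let $n\ge80$. If $\Aut(F_n)$ acts by homeomorphisms on a contractible manifold of dimension less than $\binom n3$, then $\phi^2$ has a fixed point. In particular, neither $\Aut(F_n)$ nor $\Out(F_n)$ acts properly on such a manifold.
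\end{mainthm}

\begin{mainthm}\label{thm:upper}
For $n\ge4$, the group $\Out(F_n)$ acts properly and smoothly on a contractible manifold of dimension $\binom{n+2}3+n^2+8n-7$.
\end{mainthm}

Since $\Aut(F_n)$ embeds in $\Out(F_{n+1})$, the two theorems have the following consequence.

\begin{corollary}
Both $\actdim(\Out(F_n))$ and $\actdim(\Aut(F_n))$ are equal to $n^3/6+O(n^2)$.
\end{corollary}

Thus for large $n$, any manifold that plays the role of Teichm\"uller space for $\Out(F_n)$ has much larger dimension than the symmetric space of its quotient $\GL_n(\Z)$. By contrast, the least dimension of a contractible manifold on which $\Aut(F_n)$ acts with image of order greater than two is $n$, for $n\ge 3$, by Bridson--Vogtmann \cite{BV}.

\p{Short proof sketch of Theorems \ref{thm:lower} and \ref{thm:upper}}
For Theorem \ref{thm:lower}, we first show that the fixed sets of an inversion and of a transposition of basis elements have dimensions that agree modulo a large power of $2$. This uses Galatius's computation of the stable homology of $\Aut(F_n)$. In dimensions below $\binom n3$, the congruence and Borel's formula force two finite $2$-groups $H<H'$ to have the same fixed set. The centralizer of $H$ then preserves the fixed set of $H'$, and this produces a fixed point of $\phi^2$. Borel's formula was applied to inversions in \cite{BV}. Playing coincident fixed sets against centralizers is a technique of Chen--Salter \cite{CS} and al Beaini--Chen--Tshishiku \cite{ACT}.

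For Theorem \ref{thm:upper}, we immerse a model of Outer space equivariantly in a linear representation and take a neighborhood. The period matrix of a metric graph does not determine the graph, even locally \cite{CaV}. We supplement it with a cubic form that records the positions of the edges under the Abel--Jacobi map. This accounts for the term $\binom{n+2}3$. Related second-order invariants of graphs were studied by Cheng--Katz \cite{CK}; we do not use their results.

\p{Other questions}
Our bounds differ by $2n^2+8n-7$, and we do not determine the exact value.

\begin{question}
Is $\actdim(\Out(F_n))$ eventually a polynomial in $n$? What is it for $n=3$?
\end{question}

\section{Proof of Theorem \ref{thm:lower}}

Let $\ep_i\in\Aut(F_n)$ invert $a_i$, and let $s$ exchange $a_1$ and $a_2$; both fix the other basis elements. We may assume that our manifold has no boundary, by passing to its interior.

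Call a space \emph{acyclic} if it is a finite-dimensional, separable, metrizable $\F_2$-cohomology manifold that is $\F_2$-acyclic. We write $\dim$ for its dimension as a cohomology manifold. We use the following facts from Smith theory; see \cite{Borel,Bredon} and the summary in \cite[\S4]{BV}.

If a finite $2$-group $P$ acts on an acyclic space $X$, then $X^P$ is acyclic, and in particular nonempty. Either $X^P=X$ or $\dim X^P<\dim X$. If $A$ is an elementary abelian $2$-group acting on $X$, put $m(1)=\dim X^A$, and put $m(\lambda)=\dim X^{\ker\lambda}-\dim X^A\ge0$ for each nontrivial character $\lambda$ of $A$. Borel's formula \cite[XIII.4.3]{Borel}, applied to the action of $A/B$ on $X^B$, says that
\begin{equation}\label{eq:borel}
\dim X^B=\sum_{\lambda|_B=1}m(\lambda)\qquad\text{for every }B\le A.
\end{equation}
We call $m(\lambda)$ the \emph{multiplicity} of $\lambda$.

\subsection{Step 1: a congruence for involutions}

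Let $\gamma(q)$ be the number of integers $0<j\le q$ with $j\equiv0,1,2,4\pmod 8$. Note that $\gamma(q)\ge(q-1)/2$.

\begin{proposition}\label{prop:cong}
Let $q\ge1$ and $k\ge2q+4$. If $\Aut(F_k)$ acts on an acyclic space $X$, then
\[\dim X^{s}\equiv\dim X^{\ep_1}\pmod{2^{\gamma(q)}}.\]
\end{proposition}

To prove this we attach a spherical fibration to the action, read off the codimension of a fixed set from it (Claim \ref{cl:codim}), and show that it cannot distinguish $s$ from $\ep_1$ on $\R P^q$ (Claim \ref{cl:stable}). For the general relation between spherical fibrations and dimensions of fixed sets, see \cite{OY}.

\begin{proof}[Proof of Proposition \ref{prop:cong}]
Write $\Sph_2$ for the $2$-complete sphere spectrum. For an acyclic space $X$ with one-point compactification $X^+$, let $D(X)$ be the spectrum formed by the singular complexes of the spaces $\Map_*(X^+,S^j)$. If $X^+$ is an inverse limit of finite pointed complexes $K_i$, then $D(X)$ is the homotopy colimit of the Spanier--Whitehead duals $DK_i$, because spheres are ANRs. Hence $H_{-j}(D(X);\F_2)=H^j_c(X;\F_2)$. The spectrum $D(X)$ is bounded below because $X$ is finite-dimensional. So if $d=\dim X$, Poincar\'e duality shows that the $2$-completion $T$ of $D(X)$ is equivalent to $\Sigma^{-d}\Sph_2$.

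The action on $T$ is classified by an element
\[\xi\in[B\Aut(F_k),B\GL_1(\Sph_2)].\]
The target is an infinite loop space, so $\xi$ is a class in a reduced cohomology theory. For an involution $t\in\Aut(F_k)$, let $f_t:\R P^q\to B\Aut(F_k)$ be the induced map. Let $J\in[\R P^q,B\GL_1(\Sph_2)]$ be the class of the tautological line bundle.

\begin{claim}\label{cl:codim}
If $X^t$ has codimension $c$, then $f_t^*\xi=-cJ$.
\end{claim}

\begin{proof}[Proof of Claim \ref{cl:codim}]
We work with spectra with an action of $C_2=\pair t$, up to underlying equivalence. Let $W\simeq\Sigma^{c-d}\Sph_2$ be the completion of $D(X^t)$. It has trivial action, and restriction gives an equivariant map $\rho:T\to W$.

Embed $X^+$ equivariantly in a product of intervals $[-1,1]$, on each of which $t$ acts by $\pm1$. This exhibits $X^+$ as an inverse limit of finite $C_2$-complexes $K_i$, with $(X^t)^+=\varprojlim K_i^t$. The fiber of $D(X)\to D(X^t)$ is the homotopy colimit of the spectra $D(K_i/K_i^t)$, which are built from free cells of dimension at most $0$. Therefore $\rho$ induces an isomorphism on the mod $2$ homology of homotopy orbits in degrees at least $2$.

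Let $\sigma$ be the sign representation. The cofiber sequence $S(c\sigma)_+\to S^0\to S^{c\sigma}$ shows that the obstruction to lifting $\rho$ to a map $u:T\to F(S^{c\sigma},W)$ is an equivariant map $T\wedge S(c\sigma)_+\to W$. Every such map is null, since $S(c\sigma)$ consists of free cells of dimension $j<c$, and $[\Sigma^jT,W]=\pi_{j-c}\Sph_2=0$ for these $j$. So $u$ exists.

The source and target of $u$ are both $2$-complete spheres of dimension $-d$. The mod $2$ cohomology of the homotopy orbits of each is free over $H^*(BC_2;\F_2)$ on a Thom class. If $u$ had even degree, it would kill the Thom class, so $u$ and $\rho$ would induce zero on this cohomology. This is false in high degrees. Thus $u$ is an equivalence, and the claim follows.
\end{proof}

\begin{claim}\label{cl:stable}
The maps $f_s$ and $f_{\ep_1}$ are stably homotopic.
\end{claim}

\begin{proof}[Proof of Claim \ref{cl:stable}]
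Over $B\Aut(F_k)$ there is a tautological fibration whose fiber is the rose with $k$ petals. Its Becker--Gottlieb transfer \cite{BG} defines an Euler characteristic $\chi$ in the stable cohomotopy group $\pi^0(B\Aut(F_k))$. For a finite group $P$ acting on the pointed rose, the restriction of $\chi$ to $BP$ is the image of the equivariant Euler characteristic in the Burnside ring of $P$ \cite[Ch.~IV]{LMS}.

Regard $1-\chi$ as a map $\tau:B\Aut(F_k)\to Q_kS^0$. On the symmetric group $\Sigma_k$, the class $1-\chi$ is represented by the set of petals. So $\tau|_{B\Sigma_k}$ is the Barratt--Priddy map, which is an isomorphism on $H_j(-;\Z)$ for $k>2j+1$ \cite{BP,Nak}. By Galatius \cite[Thm.~1.1]{Gal}, the map $B\Sigma_k\to B\Aut(F_k)$ is an isomorphism on $H_j(-;\Z)$ in the same range. Thus $\tau$ is a homology isomorphism in degrees at most $q+1$, and it suffices to show that $\tau f_s\simeq\tau f_{\ep_1}$.

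For $s$, the rose has one fixed vertex, one free orbit of edges, and $k-2$ fixed edges. For $\ep_1$, after subdividing the inverted petal, it has two fixed vertices, one free orbit of edges, and $k-1$ fixed edges. In both cases the equivariant Euler characteristic is $3-k-[C_2]$.
\end{proof}

By the two claims, $(\dim X^s-\dim X^{\ep_1})J=0$. It remains to find the order of $J$. By Adams \cite{AdamsVF,AdamsJ}, the tautological line bundle has order $2^{\gamma(q)}$ in $[\R P^q,B\GL_1(\Sph)]$. The fiber of $B\GL_1(\Sph)\to B\GL_1(\Sph_2)$ has finite homotopy groups of odd order in positive degrees. Hence the induced map on reduced cohomology of $\R P^q$ has kernel of odd order, and $J$ also has order $2^{\gamma(q)}$.
\end{proof}

\subsection{Step 2: two groups with the same fixed set}

Now let $n\ge80$, and let $\Aut(F_n)$ act on a contractible manifold $M$ with $\dim M<\binom n3$. Set
\[h=\ep_1s\ep_3,\qquad H=\pair{h,\ep_4,\ep_5,\ep_6},\qquad H'=\pair{H,\ep_3}.\]
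Thus $h$ sends $(a_1,a_2,a_3)$ to $(a_2,a_1^{-1},a_3^{-1})$. Both $H$ and $H'$ are finite abelian $2$-groups.

\begin{proposition}\label{prop:same}
$M^H=M^{H'}$.
\end{proposition}

\begin{proof}
Characters of $\pair{\ep_1,\dots,\ep_n}$ correspond to subsets $I\subset\{1,\dots,n\}$. The multiplicity $m(I)$ for the action on $M$ depends only on $|I|$, since $\Sigma_n$ normalizes this group. The multiplicities sum to $\dim M<\binom n3$, so
\begin{equation}\label{eq:support}
m(I)=0\qquad\text{if }3\le|I|\le n-3.
\end{equation}

Let $X=M^{\pair{\ep_4,\ep_5,\ep_6}}$ and $X'=X^{\ep_3}$. The dihedral group $D=\pair{\ep_1,s}$, with center generated by $z=\ep_1\ep_2$, acts on both spaces. For $C\le D$ put
\[\nu(C)=\dim X^C-\dim (X')^C.\]
Let $K_1=\pair{\ep_1,z}$ and $K_2=\pair{s,z}$. In each of these four-groups the two involutions other than $z$ are conjugate in $D$. So \eqref{eq:borel} gives
\[\nu(1)+2\nu(K_1)=\nu(z)+2\nu(\ep_1),\qquad \nu(1)+2\nu(K_2)=\nu(z)+2\nu(s).\]
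Hence $\nu(K_1)-\nu(K_2)=\nu(\ep_1)-\nu(s)$.

The elementary abelian group $(D\times\pair{\ep_3})/\pair z$ acts on $X^z$. Let $\mu_{ab}$ be the multiplicity of the character $(\ep_1,s,\ep_3)\mapsto(a,b,-1)$, where $a,b\in\{\pm\}$. By \eqref{eq:borel},
\[\nu(z)-\nu(K_1)=\mu_{-+}+\mu_{--},\qquad \nu(K_1)-\nu(K_2)=\mu_{+-}-\mu_{-+},\]
and
\[\dim M^H-\dim M^{H'}=\mu_{+-}+\mu_{-+}.\]
On the other hand, $\nu(z)-\nu(K_1)$ is the sum of $m(I)$ over the sets $I$ that contain $1,2,3$ and omit $4,5,6$. This sum vanishes by \eqref{eq:support}. Thus $\mu_{-+}=0$ and $\mu_{+-}=\nu(\ep_1)-\nu(s)$.

The copy of $\Aut(F_{n-4})$ on the letters $a_1,a_2,a_7,\dots,a_n$ acts on $X$ and on $X'$. Apply Proposition \ref{prop:cong} to both actions with $q=\lfloor(n-8)/2\rfloor$. It shows that $2^{\gamma(q)}$ divides $\mu_{+-}$. For $n\ge80$,
\[0\le\mu_{+-}\le\dim M<\tbinom n3<2^{(n-11)/4}\le2^{\gamma(q)}.\]
So $\mu_{+-}=0$. Hence $M^H$ and $M^{H'}$ have the same dimension, and they coincide.
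\end{proof}

\subsection{Step 3: conclusion}

Both $h\phi$ and $\phi h$ send $(a_1,a_2,a_3)$ to $(a_3^{-1}a_2a_3,\ a_3a_1^{-1}a_3^{-1},\ a_3^{-1})$. So $\phi$ centralizes $H$ and preserves the nonempty set $M^H$. By Proposition \ref{prop:same}, $\ep_3$ fixes this set pointwise, and therefore so does $\phi\ep_3\phi^{-1}$. Since $\ep_3\phi\ep_3=\phi^{-1}$, the product $(\phi\ep_3\phi^{-1})\ep_3$ equals $\phi^2$. Thus $\phi^2$ fixes $M^H$ pointwise. This proves Theorem \ref{thm:lower}.\qed

\section{Proof of Theorem \ref{thm:upper}}

Fix $n\ge4$, and set $G=\Out(F_n)$ and $V=H^1(F_n;\R)$. Let $\X$ be reduced Outer space. Its points are marked metric graphs of rank $n$ and total length $1$, with no separating edges and all valences at least $3$. It is contractible and locally finite, and $G$ acts properly on it. It is a union of open simplices, of dimension at most $3n-4$, in a simplicial complex with finitely many $G$-orbits of simplices \cite{CV}.

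For a marked graph $\Gamma$, let $\st(\Gamma)\subset\X$ be the open set of metric graphs $y$ that collapse to $\Gamma$ along a forest. We identify the edges of $\Gamma$ with the edges of $y$ outside that forest. A \emph{circuit} is an embedded circle, and a \emph{cycle} is an element of $H_1$.

An oriented edge $e$ of $y$ has a length $\ell_e$ and a \emph{class} $x_e\in V\setminus\{0\}$, which assigns to a cycle the coefficient of $e$. The \emph{period form} of $y$ is the positive definite form
\[Q(y)=\sum_e\ell_ex_e^2\in S^2V.\]
The \emph{Abel--Jacobi map} $A_y:\widetilde y\to V$ is defined on the universal cover, up to translation, by requiring its derivative along each edge $e$ to be $x_e$. A deck transformation with homology class $z$ translates it by $Q(y)(z,\cdot)$.

\subsection{Step 1: removing symmetric squares}

Suppose that $n=2k+3$. A \emph{balanced square} in $y\in\X$ is a circuit through four trivalent vertices with the following property. Deleting these vertices and the open edges at them leaves two components of rank $k$, and the third edges at the four vertices go alternately to the two components. We call these third edges the \emph{spokes}, and the edges of the circuit the \emph{sides}.

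Let $Z\subset\X$ be the set of graphs having a balanced square whose four sides have equal length and whose four spokes have equal length. For $n$ even, put $Z=\emptyset$.

\begin{proposition}\label{prop:Y}
There is a contractible $G$-invariant subcomplex $Y$ of the second barycentric subdivision such that $Y\subset\X\setminus Z$. The action on $Y$ is proper and cocompact.
\end{proposition}

\begin{proof}
We first show that $\X\setminus Z$ is contractible. We may assume that $n=2k+3$, so $k\ge1$.

A graph has at most one balanced square. Suppose that there are two. If they are disjoint, the second lies in one complementary component of the first. The first square and its other component then lie in a single complementary component of the second, which has rank greater than $k$. If they meet, the second uses a spoke of the first. It must then consist of two sides and two spokes, and these spokes end at a common trivalent vertex. The third edge at that vertex is separating. Both cases are impossible.

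The graphs with a balanced square form an open set $U$. On $U$ let $R(y)$ be the largest ratio of the lengths of two sides or of two spokes. Put $\psi=\max(0,2-R)$ on $U$ and $\psi=0$ elsewhere, so that $\psi^{-1}(1)=Z$. Define $h_t(y)$, for $t\in[0,1]$, by multiplying the lengths of the spokes by $1-t\psi(y)$ and rescaling. The spokes form a forest, so $h_t(y)\in\X$.

This homotopy is continuous on $U$. Suppose that $y_j\to y\notin U$ with $\psi(y_j)>0$. Then the length of some side or spoke of $y_j$ tends to zero. The sides have comparable lengths and form a circuit, so they do not shrink to zero. Hence all the spokes do, and $h_t(y_j)\to y$ uniformly in $t$. So the homotopy is continuous on $\X$.

It preserves $\X\setminus Z$, because it preserves the graph and the value of $R$ there. If $y\in Z$, then $h_1$ collapses the spokes, and the vertices of the old square acquire valence at least $4$. A balanced square of $h_1(y)$ would avoid these vertices, and the rank argument above excludes this. So $h_1(\X)\subset\X\setminus Z$, and $\X\setminus Z$ is homotopy equivalent to $\X$.

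Since $Z$ is defined by equalities of edge lengths, $\X\setminus Z$ is a union of open simplices of the first barycentric subdivision. Let $Y$ be the subcomplex of the second subdivision spanned by their barycenters. Then $Y\subset\X\setminus Z$, and shrinking the barycentric coordinates of all other vertices deformation retracts $\X\setminus Z$ to $Y$.
\end{proof}

\subsection{Step 2: rigidity of metric graphs}

Let $y,y'\in\st(\Gamma)$ satisfy $Q(y)=Q(y')$. For an edge $e$ of $\Gamma$, define its \emph{displacement}
\[\de_e=A_y(m)-A_{y'}(m')\in V,\]
where $m,m'$ are the midpoints of corresponding lifts of $e$. This does not depend on the lift, because the period forms agree. Changing the normalization of $A_y$ adds a common vector to all the $\de_e$.

For a subgraph $A\subset\Gamma$, let $V_A$ be the span of the classes of its edges. The \emph{blocks} of $\Gamma$ are its loops and its maximal loopless $2$-connected subgraphs. We have $V=\bigoplus_BV_B$, summed over blocks, and $V_B\cong H^1(B;\R)$. Let $y_B$ be the smallest subgraph of $y$ carrying $H_1(B)$.

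\begin{proposition}[cubic rigidity]\label{prop:rigid}
Fix an inner product on $V$, and let $p_e$ be the orthogonal projection to $x_e^\perp$. Suppose that for some weights $w_e>0$ on the edges of $\Gamma$,
\begin{equation}\label{eq:main}
\sum_ew_ex_e^2\de_e=0\ \text{ in }S^3V,\qquad\sum_ew_ep_e(\de_e)=0\ \text{ in }V.
\end{equation}
Then either $y=y'$, or $\Gamma$ has an \emph{exceptional} block $B$. This means that $B$ consists of four edges $e_1,\dots,e_4$ from a vertex $v$ to a vertex $v'$, numbered so that the following hold.
\begin{enumerate}
\item[(a)] The weights of $e_1,\dots,e_4$ are equal.
\item[(b)] Each of $y_B$ and $y'_B$ is a square with sides $e_1,\dots,e_4$ and two diagonals, one collapsing to $v$ and one to $v'$. All four diagonals have the same length. The rest of each graph is attached only at the midpoints of the diagonals.
\item[(c)] On $H_1(B)$, the diagonals of $y_B$ over $v$ and $v'$ have classes $\pm(x_{e_1}+x_{e_2})$ and $\pm(x_{e_1}+x_{e_3})$, respectively. In $y'_B$ these classes are interchanged.
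\end{enumerate}
\end{proposition}

We begin with two lemmas. The first is part of the tropical Torelli theorem \cite{CaV}. We include a short proof using the conorms of Conway--Sloane \cite{CoS}.

\begin{lemma}\label{lem:torelli}
Suppose that two connected metric graphs without separating edges have the same period form under an identification of their integral homology. Then for each $u$, the total length of the edges of class $\pm u$ is the same in both.
\end{lemma}

\begin{proof}
A class $\zeta\in H_1(-;\F_2)$ is a subgraph with even valences, so it can be oriented to form an integral cycle. Hence the minimum of $Q$ on the integral lifts of $\zeta$ is
\[\tfrac12\sum_e\ell_e\bigl(1-(-1)^{x_e(\zeta)}\bigr),\]
and it is attained exactly by these orientations. By Fourier inversion, $Q$ determines the total length of the edges with any given nonzero class modulo $2$.

The kernel of $x_e$ is spanned by the minimal lifts of those $\zeta$ with $x_e(\zeta)=0$, since these include all circuits avoiding $e$. As $x_e$ is primitive, it is determined up to sign by $Q$ and its reduction modulo $2$.
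\end{proof}

\begin{lemma}\label{lem:lines}
If $\de_e\in\R x_e$ for every edge $e$ of $\Gamma$, then $y=y'$.
\end{lemma}

\begin{proof}
Fix a vertex $v$ of the universal cover of $\Gamma$. Take the tree of $\widetilde y$ that collapses to $v$, and extend each half-edge at $v$ to an infinite ray. Call the result $T$, and extend $A_y$ linearly along the rays. Define $T'$ in the same way for $y'$. By hypothesis, the images of corresponding rays eventually coincide.

An oriented circuit $z$ of $\Gamma$ through the image of $v$ determines a bi-infinite line $L_z\subset T$. The function $A_y(\cdot)(z)$ on $T$ is the projection to $L_z$ followed by an isometry to $\R$. Every edge of $T$ has nonzero class, so the lines $L_z$ cover $T$. It follows that these functions separate points, and $A_y$ embeds $T$.

Parametrize $L_z$ by its $z$-coordinate, and let $z'$ be another circuit. If $z'$ misses the image of $v$, then the $z'$-coordinate is constant on $T$. Otherwise, along $L_z$ it has slope $\pm1$ on the interval $L_z\cap L_{z'}$ and is locally constant elsewhere. Its behavior near both ends of $L_z$ is determined by the images of the rays. So is each finite endpoint of the interval, when the interval is nondegenerate, since its $z$-coordinate is the eventual value of that coordinate on an end of $L_{z'}$. Thus $A_y(L_z)$ is determined by the images of the rays.

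Therefore $A_y(T)=A_{y'}(T')$. This identifies $T$ with $T'$, preserving ends, branch points and lengths. Since this holds for every $v$, each edge of $\Gamma$ has the same endpoints in $V$ for $y$ and $y'$, and hence the same length.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rigid}]
By Lemma \ref{lem:lines}, it suffices to show that $\de_e\in\R x_e$ for every edge $e$ in a block that is not exceptional.

\p{Reduction to one block}
Let $z$ be a circuit and $z'$ a cycle sharing no edge with $z$. Polarizing the cubic identity at $(z,z,z')$ gives
\begin{equation}\label{eq:polar}
\sum_{e\in z}w_e\de_e(z')=0.
\end{equation}
Let $B\ne B'$ be blocks and $z'\in H_1(B')$. Any two edge midpoints in $B$ are joined by a path missing $B'$, so $\de_e(z')$ is the same for all $e\in B$. By \eqref{eq:polar} it is zero. Thus $\de_e\in V_B$ for $e\in B$, and both identities in \eqref{eq:main} hold block by block. This settles blocks of rank one.

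Fix a block $B$ of rank at least two. From now on all forms are restricted to $H_1(B)$. For a vertex $v$ of $B$, let $T_v\subset y$ be the tree over $v$ spanned by the midpoints of the edges of $B$ at $v$. Define $T'_v\subset y'$ similarly. After choosing a lift of $v$, the Abel--Jacobi maps assign a \emph{position} in $V_B$ to each point of these trees.

A half-edge at $v$ outside $B$ is joined to $T_v$ at a point $p$ and to $T'_v$ at a point $p'$. We call these \emph{attachment points}. The edges outside $y_B$ and $y'_B$ have zero class on $H_1(B)$, and so do the displacements of edges outside $B$. Therefore
\begin{equation}\label{eq:attach}
\text{corresponding attachment points have the same position.}
\end{equation}

\p{A formula for the displacements}
Each segment of $T_v$ separates a set $S$ of edges of $B$ at $v$ from the others. Its class is $x_S=\sum_{e\in S}x_e$, with the edges oriented away from $v$. Since $B\setminus v$ is connected, the only linear relation among the classes of the edges at $v$ is that their sum is zero. So $\pm x_S$ determines $S$ up to complement.

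Let $\Delta_v(u)$ be the total length of class $\pm u$ in $T_v$, minus the same quantity for $T'_v$. For edges $e,e'$ at $v$,
\begin{equation}\label{eq:jump}
\de_e-\de_{e'}=\sum_{S\ni e,\ S\not\ni e'}\Delta_v(x_S)\,x_S.
\end{equation}
Lemma \ref{lem:torelli}, applied to $y_B$ and $y'_B$, gives $\sum_v\Delta_v(u)=0$ for each $u$.

A \emph{split} of $B$ is a partition $(C,C')$ of its edges into two nonempty subgraphs with exactly two common vertices. Let $u_C$ be the sum of the classes of the edges of $C$ leaving one of those vertices. Then $V_C$ is the annihilator of $H_1(C')$, and $V_C\cap V_{C'}=\R u_C$.

Suppose that $x_S+x_{S'}=0$ for sets $S,S'$ at distinct vertices $v,v'$. The corresponding cochain is the coboundary of a function that is constant on each component of $B\setminus\{v,v'\}$. Hence there is a split $(C,C')$ at $v,v'$ such that $S$ and $S'$ are the edges of $C$ at $v$ and $v'$.

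For each $u$, write the vector $(\Delta_v(u))_v$ as a combination of differences of two coordinate vectors, using only vertices where the class $\pm u$ occurs. Each difference gives a split as above. Then \eqref{eq:jump} yields
\begin{equation}\label{eq:formula}
\de_e=\tau+\sum_{C\ni e}s_Cu_C
\end{equation}
for some $\tau\in V_B$ and $s_C\in\R$. Here one side $C$ has been chosen for each split. Changing that choice affects only $\tau$ and the sign of $s_C$.

Call an edge $e$ from $v$ to $v'$ \emph{tight} if the class $\pm x_e$ occurs only in the trees over $v$ and $v'$. In that case put
\[\lambda_e=\Delta_v(x_e)=-\Delta_{v'}(x_e).\]
The term of \eqref{eq:formula} with $C=\{e\}$ is $\lambda_ex_e$. The \emph{leg} of $e$ in $T_v$ is the segment from the midpoint of $e$ to the nearest branch point. The vector $\xi_e=\de_e-\lambda_ex_e$ is the difference of the positions of this branch point in $y$ and $y'$, and the same is true at $v'$.

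\begin{claim}\label{cl:leg}
Let $e$ be tight with $\lambda_e\ne0$. Then one of its four legs has an attachment point in its interior. If moreover $\xi_e(z)=0$ for some circuit $z$ through $e$, then $\xi_e=0$.
\end{claim}

\begin{proof}[Proof of Claim \ref{cl:leg}]
If there is no such point, each leg is exactly half of $e$. Then $\Delta_v(x_e)=\Delta_{v'}(x_e)$, so $\lambda_e=0$.

By symmetry we may assume that an attachment point $p$ lies on the leg in $T_v$, at distance $d>0$ from the branch point. By \eqref{eq:attach}, the position of $p'$ relative to the branch point in $T'_v$ is $dx_e+\xi_e$. Orient $z$ along $e$. This vector has value $d>0$ on $z$. The only points of $T'_v$ whose $z$-coordinate exceeds that of the branch point lie on the leg of $e$. Hence $\xi_e\in\R x_e$, and $\xi_e(z)=0$ gives $\xi_e=0$.
\end{proof}

\p{The Tutte decomposition}
We use the following theorem \cite{Tutte,CE}. The graph $B$ is obtained from a tree of graphs, called \emph{torsos}, by gluing adjacent torsos along a pair of \emph{virtual} edges and deleting those edges. Each torso is a circuit of length at least $3$, a bond (at least $3$ parallel edges), or a simple $3$-connected graph. Each edge of a torso has a \emph{branch}. For a real edge this is the edge itself, and for a virtual edge it is the part of $B$ behind it. Every split of $B$ arises from a split of a torso by replacing edges with their branches.

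Call a torso \emph{rigid} if it is $3$-connected or is a bond with three edges. The theorem has two consequences.
\begin{enumerate}
\item[(T1)] If $A$ is the branch of a virtual edge, with complement $A'$, then every split has a side containing $A$ or $A'$.
\item[(T2)] If $N$ is rigid, then every split has a side contained in one branch of $N$.
\end{enumerate}

\begin{claim}\label{cl:branch}
If $A$ is the branch of a virtual edge, then $\de_e\in V_A$ for all $e\in A$.
\end{claim}

\begin{proof}[Proof of Claim \ref{cl:branch}]
Let $z'\in H_1(A')$. By (T1), each split either has all of $A$ on one side or satisfies $u_C(z')=0$. So by \eqref{eq:formula}, the number $\de_e(z')$ is the same for all $e\in A$. If $A$ contains a circuit, this number is zero by \eqref{eq:polar}.

Otherwise $A$ is a path with an interior vertex $v$, which has valence two in $B$. Since $v$ has valence at least three in $\Gamma$, the trees $T_v,T'_v$ contain attachment points. These trees are segments whose class vanishes on $z'$. So the number is zero by \eqref{eq:attach}.
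\end{proof}

Fix a torso $N$ that has a real edge. Let $V_N\cong H^1(N;\R)$ be the space of forms that vanish on the homology of all virtual branches of $N$. Applying Claim \ref{cl:branch} to the complements of these branches shows that $\de_e\in V_N$ for each real edge $e$.

Choose a path across each virtual branch, and restrict the cubic identity to the resulting subdivision of $N$. By Claim \ref{cl:branch}, a virtual branch $A$ contributes an element of $S^3V_A$. We obtain
\begin{equation}\label{eq:torso}
\sum_{e\text{ real}}w_ex_e^2\de_e+\sum_{f\text{ virtual}}c_fx_f^3=0\quad\text{in }S^3V_N
\end{equation}
for some $c_f\in\R$. We now treat each type of torso.

\p{Circuits}
Here $V_N=\R x_e$, so $\de_e\in\R x_e$.

\p{Rigid torsos}
Every real edge $e$ is tight. Otherwise there is a split $(C,C')$ with $C\ne\{e\}$ in which $e$ is the only edge of $C$ at one of the two common vertices. That vertex has valence at least three in $N$, so neither side lies in a branch. This contradicts (T2).

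Use (T2) to choose each side $C$ in \eqref{eq:formula} inside a branch. Then $\de_e=\tau+\lambda_ex_e$ for real $e$, so $\tau\in V_N$. Also $\de_e-\tau\in V_A$ for $e$ in the branch $A$ of a virtual edge $f$. By Claim \ref{cl:branch}, $\tau\in V_A\cap V_N=\R x_f$. We show that $\tau=0$.

If there are at least two virtual edges, their classes are not proportional, so $\tau=0$. If there are none, pair the second identity in \eqref{eq:main} with $\tau$. This gives $\sum w_e|p_e(\tau)|^2=0$, so $\tau=0$ because $B$ has rank at least two.

Suppose there is exactly one virtual edge $f$, and that $\tau=sx_f$ with $s\ne0$. Each real edge lies on a circuit $z$ avoiding $f$, and $\tau(z)=0$. By Claim \ref{cl:leg}, every $\lambda_e$ vanishes. Dividing \eqref{eq:torso} by $x_f$ gives $s\sum w_ex_e^2+c_fx_f^2=0$. Evaluating on $z$ gives a contradiction.

\p{Bonds with at least four edges}
Number the edges $1,\dots,k$, so that $x_1,\dots,x_{k-1}$ is a basis of $V_N$ and $x_k=-(x_1+\dots+x_{k-1})$. Equation \eqref{eq:torso} has the form $\sum x_i^2\sigma_i=0$, with $\sigma_i=w_i\de_i$ for real edges. If $\sigma_k=0$, then all $\sigma_i$ vanish, since the monomials $x_i^2x_j$ with $i,j<k$ are distinct.

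If there is a virtual edge, take it to be the last one. Then $\sigma_k=c_kx_k$, and the coefficient of $x_1x_2x_3$ gives $c_k=0$. If $k\ge5$, write $\sigma_k=\sum_{i<k} d_ix_i$. The squarefree monomials give $d_a+d_b+d_c=0$ for all distinct $a,b,c<k$, so again $\sigma_k=0$.

\p{The remaining case}
Now $B$ consists of four edges from $v$ to $v'$, all of them tight. Put $u_i=x_{e_1}+x_{e_{i+1}}$ for $i=1,2,3$. Then
\[x_e=\tfrac12\sum_i\eta_i(e)u_i,\]
where the functions $1,\eta_1,\eta_2,\eta_3$ on the four edges take values $\pm1$, are orthogonal, and satisfy $\eta_1\eta_2=\eta_3$.

Write $w_e\de_e=\sigma_0+\sum_i\eta_i(e)\sigma_i$. The cubic identity becomes
\[(u_1^2+u_2^2+u_3^2)\sigma_0+2(u_2u_3\sigma_1+u_1u_3\sigma_2+u_1u_2\sigma_3)=0.\]
Hence $\sigma_0=0$ and $\sigma_i=\alpha_iu_i$, with $\alpha_1+\alpha_2+\alpha_3=0$. We assume that the $\alpha_i$ are not all zero, and show that $B$ is exceptional.

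The tree $T_v$ consists of four legs and a central segment, possibly of length zero, whose class is one of the $\pm u_i$. Call the midpoint of this segment the \emph{center}. Let $\tau=\sum\tau_iu_i$ be the difference of the positions of the centers of $T_v$ and $T'_v$, and put $s_i=\Delta_v(u_i)$. At most one $s_i$ is positive, at most one is negative, and
\[\de_e=\tau+\tfrac12\sum_is_i\eta_i(e)u_i+\lambda_ex_e.\]
Comparing $u_i$-coordinates gives
\begin{equation}\label{eq:coords}
\eta_i(e)\tau_i+\tfrac12(s_i+\lambda_e)=\alpha_i/w_e.
\end{equation}
Let $\{i,j,l\}=\{1,2,3\}$, and let $\pair\cdot$ denote the average over the four edges. Subtract the equations for $i$ and $j$, and average against $1$, $\eta_i$ and $\eta_l$. We get
\[s_i-s_j=2(\alpha_i-\alpha_j)\pair{1/w},\quad \tau_i=(\alpha_i-\alpha_j)\pair{\eta_i/w},\quad 0=(\alpha_i-\alpha_j)\pair{\eta_l/w}.\]
In particular, the $s_i$ are not all zero.

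Suppose that only one is nonzero, say $s_3$. Then $\alpha_1=\alpha_2$ and $\tau_1=\tau_2=0$. So $\xi_e=(\tau_3+\frac12s_3\eta_3(e))u_3$, which is nonzero for some $e$. This edge lies on a circuit on which $u_3$ vanishes, so $\lambda_e=0$ by Claim \ref{cl:leg}. Then \eqref{eq:coords} gives $\alpha_1=\alpha_2=0$, hence $\alpha_3=0$, a contradiction.

So after renumbering, $s_1>0>s_2$ and $s_3=0$. The $\alpha_i$ are then distinct. The averaged equations show that $w$ is constant on $B$ and that $\tau=0$.

Measure positions from the common position of the two centers. Every other point of $T_v$ has $u_1$-coordinate larger in absolute value than its $u_2$-coordinate, and the opposite holds on $T'_v$. By \eqref{eq:attach}, all attachment points over $v$ are at the centers. The same argument applies at $v'$, where $\Delta_{v'}(u_i)=-s_i$.

By Claim \ref{cl:leg}, all $\lambda_e$ vanish. Now \eqref{eq:coords} gives $s_i=2\alpha_i/w$. So $\alpha_3=0$ and $s_1=-s_2$. This establishes (a), (b) and (c), and completes the proof of Proposition \ref{prop:rigid}.
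\end{proof}

\subsection{Step 3: an equivariant immersion}

Let $Y$ be as in Proposition \ref{prop:Y}. Put
\[W=S^2V\oplus S^2V\oplus S^3V\oplus V\oplus\R^{6n-7},\]
with trivial action on the last summand. Then $\dim W=\binom{n+2}3+n^2+8n-7$.

\begin{proposition}\label{prop:immerse}
There is a continuous, locally injective, $G$-equivariant map $F:Y\to W$ that is semialgebraic on each simplex.
\end{proposition}

\p{A system of cutoff functions}
For $y\in\st(\Gamma)$, let $g_\Gamma(y)$ be the length of the shortest edge of $\Gamma$ in $y$, minus the length of the longest collapsed edge. The latter is taken to be zero if nothing is collapsed. Fix a small $\theta>0$. Put $\rho_\Gamma=\max(0,g_\Gamma-\theta)$ on $\st(\Gamma)$, and $\rho_\Gamma=0$ elsewhere.

These functions are continuous, and the sets $\{g_\Gamma\ge\theta\}$ form a locally finite family of closed subsets of $\X$. If $g_\Gamma(y)>0$, then $\Gamma$ is obtained by collapsing all edges of $y$ below some length. So such graphs $\Gamma$ form a chain under collapse, and each is fixed by the stabilizer $G_y$.

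By cocompactness, all circuits of graphs in $Y$ have length at least some $c>0$. List $0$ and the edge lengths of $y\in Y$ in increasing order, stopping when the listed edges first contain a circuit. There are fewer than $3n$ edges, so two consecutive entries differ by at least $c/(3n)^2$. We take $\theta<c/(3n)^2$. Then for each $y\in Y$, some $\rho_\Gamma(y)$ is positive.

\p{Construction of $F$}
Let $y\in\st(\Gamma)$, and let $d,e$ be edges of $\Gamma$. Lift each embedded path in $\Gamma$ from the midpoint of $d$ to the midpoint of $e$ to a path in $y$ between the corresponding midpoints. Let $a_\Gamma(y;d,e)\in V$ be the average change of $A_y$ along these paths. For an edge $e$ of $y$, put
\[b_e(y)=\sum_{\Gamma_1}\ \sum_{d\in\Gamma_1}\ \sum_{\Gamma_2\ni e}\rho_{\Gamma_1}(y)\,\rho_{\Gamma_2}(y)\,a_{\Gamma_1\vee\Gamma_2}(y;d,e),\]
where $\Gamma_1\vee\Gamma_2$ is whichever of the two graphs has more edges.

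Let $L_e(y)$ be the total length of the edges of $y$ of class $\pm x_e$. Let $p_e$ be the projection to $x_e^\perp$ for the inner product on $V$ dual to $Q(y)$. For a vertex $v$ of $\Gamma$, let $\kappa_\Gamma(v)$ be the largest rank of the closure of a component of $\Gamma\setminus v$. Define
\begin{gather*}
C(y)=\sum_eL_e(y)\,x_e^2\,b_e(y),\qquad \Lambda(y)=\sum_eL_e(y)\,p_e(b_e(y)),\\
Q'(y)=\sum_\Gamma\rho_\Gamma(y)\sum_{v\in\Gamma}\kappa_\Gamma(v)\sum_{f\text{ collapsed to }v}\ell_fx_f^2.
\end{gather*}
Each of these is a locally finite sum of terms that are continuous on an open star and supported in a closed subset of it. So they are continuous. They are also equivariant and semialgebraic on each simplex.

Finally, $Y/G$ is a compact polyhedron of dimension at most $3n-4$. Let $j:Y\to\R^{6n-7}$ be induced by a piecewise linear embedding of $Y/G$. Set $F=(Q,Q',C,\Lambda,j)$.

\begin{proof}[Proof of Proposition \ref{prop:immerse}]
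Fix $y_0\in Y$. Choose a $G_{y_0}$-invariant neighborhood $U$ that is disjoint from its other translates and meets only those sets $\{g_\Gamma\ge\theta\}$ that contain $y_0$. Suppose that $y,y'\in U$ and $F(y)=F(y')$.

The coordinate $j$ shows that $y'=gy$ for some $g\in G_{y_0}$. Every $\Gamma$ with $\rho_\Gamma$ nonzero somewhere on $U$ is fixed by $g$. Hence $\rho_\Gamma(y)=\rho_\Gamma(y')$ for all $\Gamma$. We write $\rho_\Gamma$ for this common value, and from now on let $\Gamma$ be the largest graph for which it is positive.

Since $Q(y)=Q(y')$, the displacements $\de_e$ are defined for the edges of $\Gamma$. Normalize them so that $\sum_{\Gamma_1}\rho_{\Gamma_1}\sum_{d\in\Gamma_1}\de_d=0$. Each difference $a_{\Gamma_1\vee\Gamma_2}(y;d,e)-a_{\Gamma_1\vee\Gamma_2}(y';d,e)$ equals $\de_e-\de_d$. Therefore
\[b_e(y)-b_e(y')=KP_e\de_e,\qquad K=\sum_{\Gamma_1}\sum_{d\in\Gamma_1}\rho_{\Gamma_1},\quad P_e=\sum_{\Gamma_2\ni e}\rho_{\Gamma_2}.\]
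Edges outside $\Gamma$ have $b_e=0$, and $L_e(y)=L_e(y')$ by Lemma \ref{lem:torelli}. So the equalities $C(y)=C(y')$ and $\Lambda(y)=\Lambda(y')$ give \eqref{eq:main} with $w_e=L_e(y)P_e>0$.

Suppose that $y\ne y'$. By Proposition \ref{prop:rigid}, there is an exceptional block $B$ with vertices $v,v'$. For $e\in B$, property (b) gives $L_e(y)=\ell_e(y)$, and $P_e$ is a nondecreasing function of $\ell_e(y)$. By (a), the four edges of $B$ therefore have the same length in $y$.

Let $r,r'$ be the ranks of the parts of $\Gamma$ attached to $B$ at $v,v'$, so that $r+r'=n-3>0$. If $r=r'$, the four edges form a balanced square in $y$ whose spokes are the halves of the diagonals. Then $y\in Z$, contrary to the choice of $Y$. So we may assume that $r>r'$.

The four edges have equal length and form a circuit in $y$, so they all survive in every $\Gamma_2$ with $\rho_{\Gamma_2}>0$. In each such graph,
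\[\kappa_{\Gamma_2}(v')=r+3>\max(r'+3,r)\ge\kappa_{\Gamma_2}(v).\]
Let $t>0$ be the length of the diagonals. By (c), the restriction of $Q'(y)-Q'(y')$ to $H_1(B)$ is
\[\pm t\Bigl(\sum_{\Gamma_2}\rho_{\Gamma_2}\bigl(\kappa_{\Gamma_2}(v')-\kappa_{\Gamma_2}(v)\bigr)\Bigr)\bigl((x_{e_1}+x_{e_2})^2-(x_{e_1}+x_{e_3})^2\bigr).\]
This is nonzero, a contradiction. So $F$ is injective on $U$.
\end{proof}

\subsection{Step 4: conclusion}

It remains to take an immersed neighborhood of $Y$ in $W$. Give $Y$ an invariant proper metric $d$, and choose an invariant continuous family of Euclidean norms $|\cdot|_y$ on $W$, indexed by $y\in Y$. By cocompactness there is $r>0$ such that $F$ is injective on closed balls of radius $2r$. By cocompactness again, there is $\eta>0$ such that the open balls
\[B_y=\{w\in W:|w-F(y)|_y<\eta\}\]
satisfy $B_y\cap B_{y'}=\emptyset$ whenever $r\le d(y,y')\le2r$.

Form $N$ from the disjoint union of the $B_y$ by gluing $B_y$ to $B_{y'}$ along their intersection in $W$ whenever $d(y,y')<r$. The choice of $\eta$ makes this an equivalence relation. Points of $N$ with different images in $W$ are separated by those images, and distinct points with the same image lie in disjoint charts. The charts indexed by a countable dense subset of $Y$ cover $N$. So $N$ is a real analytic manifold of dimension $\dim W$.

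The group $G$ acts on $N$ by maps that are affine in these charts. The action is proper, because $gB_y$ meets $B_{y'}$ in $N$ only if $d(gy,y')<r$. The map $y\mapsto F(y)\in B_y$ embeds $Y$ equivariantly in $N$ as a closed subanalytic subset.

Let $G_0<G$ be a torsion-free normal subgroup of finite index. Then $Y/G_0$ is a compact subanalytic subset of the analytic manifold $N/G_0$. Embed that manifold properly and analytically in a Euclidean space. Let $\beta$ be the sum of the $G/G_0$-translates of the function on $N/G_0$ given by distance to $Y/G_0$. It is invariant, proper and subanalytic, and its zero set is $Y/G_0$.

By the triangulation theorem and Hardt's triviality theorem \cite[Chs.~8, 9]{vdD}, the inclusion $Y/G_0\subset\{\beta<c'\}$ is a homotopy equivalence for small $c'>0$. The preimage of $\{\beta<c'\}$ in $N$ is therefore a $G$-invariant open set homotopy equivalent to $Y$. It is a contractible manifold of dimension $\binom{n+2}3+n^2+8n-7$ with a proper smooth action of $G$. This proves Theorem \ref{thm:upper}.\qed

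\end{document}
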